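\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\sC}{\mathsf C}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Unique continuation at the fastest speed]{Leakage, unique continuation at the fastest speed, and boundary control in multi-velocity systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Waves in a multi-velocity system spread with the fastest speed, while the known unique continuation theorems propagate zeros with the slowest. We prove that for generic smooth coefficients this gap does not exist: unique continuation holds across every hypersurface that moves more slowly than the fastest wave, including the slow characteristics. For the Lam\'e system with analytic wave speeds a generic smooth density suffices, and the same holds for a class of anisotropic media. Genericity cannot be dropped, since the property fails for every analytic Lam\'e system. We deduce that a generic elastic body is approximately controllable in the whole region filled by pressure waves, and not only in the region filled by shear waves. We also prove that, among such bodies, measurements on any open part of the boundary determine the density and the full stiffness tensor in the optimal time, with no assumption on the rays.
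\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a hyperbolic system with several velocities, supports and zeros appear to travel at different speeds. The support of a solution spreads with the fastest velocity, but its zeros are known to spread only with the slowest. For the scalar wave equation the two speeds are equal by Tataru's theorem \cite{Tat95}, and the Boundary Control method rests on this equality. We show that it also holds for generic multi-velocity systems.

Let $X\subset\R^n$ be open, $n\geq2$, and write $z=(t,x)$. We consider operators
\begin{equation}\label{eq:L}
L=\partial_t^2-\sum_{j,k}a^{jk}(x)\partial_j\partial_k+\sum_jb^j(x)\partial_j+V(x)
\end{equation}
with real $m\times m$ coefficients, such that $a(x,\xi)=\sum a^{jk}(x)\xi_j\xi_k$ is symmetric and positive definite for $\xi\neq0$. Let $c(x,\xi)^2$, $c>0$, be its largest eigenvalue and $e(x,\xi)$ a corresponding unit eigenvector. We will assume:
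\begin{itemize}
\item \textbf{(F)}: the eigenvalue $c(x,\xi)^2$ is simple for all $x$ and all $\xi\neq0$.
\end{itemize}
The slower sheets may cross in any way. We call a real covector $\nu=(\nu_0,\nu')$ at $(t,x)$ \emph{subsonic} if $|\nu_0|<c(x,\nu')$.

\begin{definition}
$L$ has \emph{fast unique continuation} (FUC) if the following holds. Whenever $\psi$ is $C^2$ near a point $z_0$ and $d\psi(z_0)$ is subsonic, every $C^{1,1}$ solution of $Lv=0$ near $z_0$ which vanishes where $\psi<\psi(z_0)$ vanishes near $z_0$.
\end{definition}

The characteristic surfaces of the slower sheets have subsonic conormals. Thus (FUC) is a uniqueness statement across characteristics. For the Lam\'e system it says that a shear front can never advance into a region at rest.

\subsection{Motivation}
Let $u^f$ be the elastic wave in a body $\Omega$ produced by a control $f$ on $\Gamma\subset\partial\Omega$. The state $u^f(T)$ is supported in the region $\Omega(\Gamma,T)$ that pressure waves fill in time $T$. Belishev and Lasiecka \cite{BL02} proved approximate controllability in the smaller region filled by shear waves. The underlying uniqueness theorem is due to Eller, Isakov, Nakamura and Tataru \cite{EINT02}. Which states can be reached between the two fronts has remained unclear, and this is a basic obstacle to a Boundary Control method for elasticity, see \cite{Bel07}. In a homogeneous body, every smooth divergence free field supported between the fronts is orthogonal to all reachable states. So one would expect controllability in $\Omega(\Gamma,T)$ to fail.

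This obstacle is the starting point of Yi \cite{Yi26}, who replaces controllability by a microlocal study of the operators $(W^T)^*KW^T$, where $W^Tf=u^f(T)$. Yi shows that leakage between polarizations reveals collisions of fast and slow rays for suitable weights $K$. For the self-adjoint weight, which is the one given by boundary measurements, the leakage cancels modulo smoothing operators. We use an effect of leakage that is invisible modulo smoothing operators and that survives self-adjointness.

The inverse problem for the Lam\'e system was solved under simplicity or convex foliation assumptions in \cite{Rac00,SUV18,Bha18,Zha25}. Following the solution of the static problem \cite{OAI26,DD26}, Diao, Dong, Durdiev and Zhou \cite{DDDZ26} removed the geometric assumptions in three dimensions. They use the whole boundary and an observation time exceeding twice the \emph{shear} filling time. For anisotropic media, we refer to \cite{HNZ19} for the piecewise analytic case and to \cite{ISSW26} for generic determination at the boundary.

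\subsection{Leakage and precursors}
When a slow front passes a small scatterer, the scatterer radiates a fast wave, and this precursor overtakes the front. One has to exclude that the precursor is cancelled by the rest of the solution, about which nothing is known behind the front.

We test the solution against a fast wave with a complex phase and large frequency $k$. On the support of the solution this wave decays like a Gaussian away from one point of the front, so the unknown rest contributes $O(e^{-\gamma k})$. A scatterer of strength $e^{-\gamma k/2}$ is therefore detected. Such a scatterer can have exponentially small radius and still be small in $C^N$. A Laplace transform in time then shows that the solution must nearly vanish at the scatterer for a definite time after the front has passed.

Exponential accuracy requires an analytic background. The essential point is that $\gamma$ does not depend on the size of the lower order terms. We may thus take these terms to be arbitrary polynomials and apply Baire's theorem, in the spirit of Lewy's example \cite{Lew57}.

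\subsection{Overview and main results}
In Section \ref{sec:waves} we construct the complex fast waves, and in Section \ref{sec:reduction} we set up the category argument. Section \ref{sec:toy} proves (FUC) for wave systems coupled by a generic potential, see Theorem \ref{thm:toy}. The main result is Theorem \ref{thm:elastic} in Section \ref{sec:lame}: \emph{generic elastic media have (FUC)}. Proposition \ref{prop:analytic} shows that the exceptional Lam\'e systems are also dense. In Section \ref{sec:control} we obtain, for media with (FUC),
\[
\overline{\{u^f(T)\}}=L^2(\Omega(\Gamma,T))\qquad\text{for all $\Omega$, $\Gamma$ and $T$,}
\]
see Theorem \ref{thm:control}. In Section \ref{sec:inverse} we prove that measurements on $(0,2T)\times\Gamma$ determine the density and the stiffness tensor in $\Omega(\Gamma,T)$, see Theorem \ref{thm:inverse}.

Generic always means residual in the $C^\infty$ topology. The proof does not exhibit an explicit medium with (FUC), and Theorem \ref{thm:inverse} compares two media that both have it.

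\section{Complex fast waves for general multi-velocity system}\label{sec:waves}

In this section the $a^{jk}$ are fixed, analytic near $x=0$, and satisfy \textbf{(F)}. The lower order coefficients are holomorphic on a fixed complex polydisc about $0$ and are otherwise arbitrary. Dot products are bilinear. We fix $A>0$ and a subsonic covector $\nu$ at $0$ with $\nu_0>0$, and put
\[
\varphi(z)=\nu\cdot z+A|z|^2,\qquad \ell(x,\zeta)=\zeta_0^2I-a(x,\zeta').
\]

\subsection{Complex phases}

\begin{lemma}\label{lem:covector}
There is $\zeta^*\in\C^{1+n}$ with $\re\zeta^*=\nu$ such that $0$ is a simple eigenvalue of $\ell(0,\zeta^*)$. If $p(x,\zeta)$ is the holomorphic continuation of this eigenvalue and $Z=(Z_0,Z')=\partial_\zeta p(0,\zeta^*)$, then $\nu\cdot Z\neq0$ and $Z'$ is not a complex multiple of a real vector.
\end{lemma}
\begin{proof}
We suppress $x=0$. The function $c^2$ is the maximum of the positive definite quadratic forms $\xi\mapsto w\cdot a(\xi)w$, $|w|=1$. So its Hessian is positive definite, and the Hessian $c''(\xi)$ of $c$ is nonnegative with kernel $\R\xi$.

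We have $\nabla c(\pm\nu')\cdot\nu'=\pm c(\nu')$, and $\R^n\setminus0$ is connected. Hence there is a real $\xi$ with $\nabla c(\xi)\cdot\nu'=\nu_0$, and it is not parallel to $\nu'$. The function $g(s)=c(\xi+s\nu')-s\nu_0$ is analytic near $0$, with $g'(0)=0<g''(0)$. For small $\epsilon>0$, the equation $g(s)=g(0)-\epsilon^2$ has a root $s=i\epsilon(2/g''(0))^{1/2}+O(\epsilon^2)$. Set
\begin{equation}\label{eq:zeta}
\zeta^*=\frac{(c(\xi+s\nu'),\,\xi+s\nu')}{i\im s}=\frac{(g(0)-\epsilon^2,\xi)+s\nu}{i\im s}.
\end{equation}
Then $\re\zeta^*=\nu$, and $0$ is a simple eigenvalue by \textbf{(F)} and homogeneity. The vector $Z$ is a nonzero multiple of $(1,-\nabla c(\xi+s\nu'))$, whose product with $\nu$ is $-g'(s)\neq0$. As $\epsilon\to0$, the real part of $\nabla c(\xi+s\nu')$ tends to $\nabla c(\xi)$, and the imaginary part divided by $\im s$ tends to $c''(\xi)\nu'\neq0$. These limits are independent, because only the second is orthogonal to $\xi$.
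\end{proof}

Write $\kappa=\zeta^*_0$, so that $\re\kappa=\nu_0>0$. We keep the letter $e$ for the holomorphic continuation of the eigenvector.

\begin{lemma}\label{lem:phase}
There is a function $\Phi_\theta(z)$, holomorphic near $(z,\theta)=(0,0)\in\C^{1+n}\times\C^n$, with $\Phi_\theta(0)=0$ and $d\Phi_0(0)=\zeta^*$, such that
\begin{enumerate}
\item $p(x,d\Phi_\theta)=0$, and for each $z$ the map $\theta\mapsto d\Phi_\theta(z)$ is a local biholomorphism into $\{p(x,\cdot)=0\}$;
\item $\Phi_0(t,0)=\kappa t+O(t^3)$;
\item $\re\Phi_0(z)\geq|z|^2$ for all small real $z$ with $\varphi(z)\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be the real hyperplane $\nu\cdot z=0$. Its complexification is transversal to $Z$. We can therefore solve the eikonal equation with data
\[
\Phi_\theta|_H=\zeta^*\cdot z+\theta\cdot z+(A+2)\,z\cdot z+iB(z,z).
\]
Here $\theta$ is a small complex linear form on $H$, and $B$ is a real symmetric form on $H$ to be chosen. This gives (1).

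Differentiating the eikonal equation shows that $\Phi_0''(0)Z$ does not depend on $B$. Decompose the unit time vector as $\alpha Z+h_1+ih_2$ with $\alpha\in\C$ and $h_1,h_2\in H$. Then $\alpha=\nu_0/(\nu\cdot Z)\neq0$. The spatial part of $h_1+ih_2$ is $-\alpha Z'$, so $h_1,h_2$ are linearly independent. Now $\frac12\partial_t^2\Phi_0(0)$ is a constant independent of $B$ plus
\[
i\bigl(B(h_1,h_1)-B(h_2,h_2)\bigr)-2B(h_1,h_2).
\]
We choose $B$ to make the sum zero, which gives (2). Finally, with $\sigma=\nu\cdot z$,
\[
\re\Phi_0(z)=\sigma+(A+2)|z|^2+O(|\sigma||z|+|z|^3).
\]
Considering separately $\sigma\geq0$ and $-A|z|^2\leq\sigma<0$ gives (3).
\end{proof}

\subsection{Exact progressing waves}
Convergent progressing wave expansions are classical \cite{Lud60,Ham69}, and so are the weighted norms used below, compare \cite{Sjo82}. We give the proof because we need to know how the constants depend on the lower order terms. For a scalar function $F$ and a vector amplitude $w$,
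\begin{equation}\label{eq:conj}
L\bigl(F(\Phi)w\bigr)=F''(\Phi)\,\ell(x,d\Phi)w+F'(\Phi)\,Mw+F(\Phi)\,Lw,
\end{equation}
where $M$ is a first order operator with principal part $\partial_\zeta\ell(x,d\Phi)\cdot\partial_z$.

\begin{lemma}\label{lem:amplitude}
Let $\Phi$ be holomorphic near $0$. Let $p$ be a semisimple eigenvalue of $\ell$ of constant multiplicity near $(0,d\Phi(0))$, with $p(x,d\Phi)=0$ and $\partial_\zeta p\neq0$. There are a complex neighborhood of $0$ and a constant $C_1$, both independent of the lower order coefficients, such that the equations
\[
\ell(x,d\Phi)w_j+Mw_{j-1}+Lw_{j-2}=0,\qquad j\geq0,\quad w_{-1}=w_{-2}=0,
\]
have holomorphic solutions there with $w_0$ nowhere zero and $|w_j|\leq CC_1^jj!$. The statement is locally uniform in holomorphic parameters of $\Phi$.
\end{lemma}
\begin{proof}
Choose a holomorphic frame adapted to the kernel and the range of $\ell(x,d\Phi)$. In it $w=(\alpha,\beta)$ and $\ell=\operatorname{diag}(0,\ell_2)$, with $\ell_2$ invertible. The upper left block of $\partial_\zeta\ell$ is $(\partial_\zeta p)I$. Take holomorphic coordinates $(z_1,z')$ in which $\partial_\zeta p\cdot\partial_z=\partial_1$, and include any parameters in $z'$. The equations become
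\[
\beta_j=-\ell_2^{-1}(Mw_{j-1}+Lw_{j-2})_2,\qquad
(\partial_1+G)\alpha_j=-M_{12}\beta_j-(Lw_{j-1})_1,
\]
with a matrix function $G$. On $z_1=0$ we let $\alpha_0$ be a nonzero constant and $\alpha_j=0$ for $j\geq1$.

Put $d=R-|z_1|-|z'|_\infty$, with $R$ so small that all coefficients are holomorphic near $\{d\geq0\}$. The equations for $\alpha_j$ are linear ordinary differential equations. So every $w_j$ is holomorphic near this set, and $w_0$ has no zeros. Let $\|f\|_j=\sup_{d>0}d^j|f|$. Cauchy's inequality on discs of radius $d/(j+1)$, and integration along a segment, give
\[
\|\partial f\|_{j+1}\leq3(j+1)\|f\|_j,\qquad
\Bigl\|\int_0^{z_1}f\Bigr\|_j\leq\frac1j\|f\|_{j+1},\qquad \|f\|_{j+1}\leq R\|f\|_j.
\]
Let $C_0$ denote constants independent of the lower order coefficients. These coefficients enter neither the principal part of $L$ nor that of $M$. With $m_j=\|w_j\|_j$ we thus get
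\begin{align*}
\|\beta_j\|_j&\leq(C_0j+C)m_{j-1}+(C_0j^2+Cj)m_{j-2},\\
j\|\alpha_j\|_j&\leq C\|\alpha_j\|_j+(C_0j+C)\|\beta_j\|_j+(C_0j^2+Cj)m_{j-1}.
\end{align*}
For all large $j$ it follows that $m_j\leq C_0(jm_{j-1}+j^2m_{j-2})$, and so $m_j\leq C(4C_0+4)^jj!$. Restricting to $d>R/2$ finishes the proof.
\end{proof}

\subsection{Waves adapted to a time line}
Let $B_\delta$ be the real ball of radius $\delta$ about $0$ in $\R^{1+n}$. For small $y\in\R^n$ and $\eta>0$, let $t_y=O(\eta+|y|)$ be the small root of $\varphi(t,y)=-\eta$. Put
\[
h_k(t)=e^{-k\kappa(t-t_y)},\qquad \gamma=\delta^2/10,\qquad
S=\{\delta/2\leq|z|\leq\delta,\ \varphi\geq-\eta\}.
\]

\begin{lemma}\label{lem:test}
Let $\D$ be a sufficiently small disc about $0\in\C$, and then let $\delta>0$ be sufficiently small. There are a neighborhood $\Theta$ of $\theta=0$ and $\eta_0>0$ such that the following holds for $\theta\in\Theta$, $|y|\leq\eta_0$ and $0<\eta\leq\eta_0$. None of these choices depends on the lower order coefficients.

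There are holomorphic functions $\tau$, $w_0$, $K$ such that, for every $f$ holomorphic on $\D$,
\begin{equation}\label{eq:u}
u(z)=w_0(z)f(\tau(z))+\int_\delta^{\tau(z)}K(z,t')f(t')\,dt'
\end{equation}
solves $Lu=0$ near $\overline{B_\delta}$ and near $\D\times\{y\}$. They are defined for $z$ near $\overline{B_\delta}\cup(\overline\D\times\{y\})$ and $t'$ near $\overline\D$. We have $\tau(t,y)=t$, and $d\tau$ and $w_0$ are nonzero multiples of $d\Phi_\theta$ and $e(x,\nabla_x\Phi_\theta)$. If
\begin{equation}\label{eq:fbound}
|f(t)|\leq C\max\bigl(|h_k(t)|,|h_k(\delta)|\bigr)\quad\text{on }\D,
\end{equation}
then for large $k$ and $|\alpha|\leq2$,
\begin{align}
|\partial^\alpha u|&\leq C'k^2e^{-\gamma k}&&\text{on }S,\label{eq:shell}\\
|\partial^\alpha u|&\leq C'k^2&&\text{on }\{z\in B_\delta:|x-y|\leq1/k,\ t\geq t_y-1/k\}.\label{eq:tube}
\end{align}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:amplitude} to $\Phi=\Phi_\theta$. If $F_j'=F_{j-1}$, then $\sum_{j\geq0}F_j(\Phi)w_j$ is a solution wherever it converges locally uniformly, by \eqref{eq:conj}. Let $F_j$ be the iterated integrals of $F_0$ from a point $\sigma_0$. The sum is then an integral operator of Bergman's type \cite{Ber61},
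\[
w_0F_0(\Phi)+\int_{\sigma_0}^{\Phi}\sum_{j\geq1}w_j\frac{(\Phi-\sigma)^{j-1}}{(j-1)!}\,F_0(\sigma)\,d\sigma,
\]
and the inner series converges for $|\Phi-\sigma|<1/C_1$. Since $\kappa\neq0$, the equation $\Phi_\theta(\tau(z),y)=\Phi_\theta(z)$ defines $\tau$, holomorphically in $(z,\theta,y)$ near $0$. The substitutions $\sigma=\Phi_\theta(t',y)$, $\sigma_0=\Phi_\theta(\delta,y)$ and $f(t')=F_0(\sigma)$ give \eqref{eq:u}. We take $\delta$ so small that $\delta\in\D$ and $\tau(z)\in\D$ for complex $|z|\leq2\delta$.

For $\theta=0$ and $y=0$, Lemma \ref{lem:phase}(2) gives $\kappa\tau=\Phi_0+O(|z|^3)$. So $\re(\kappa\tau)\geq\delta^2/8$ where $\delta/2\leq|z|\leq\delta$ and $\varphi\geq0$. By continuity, for small $\Theta$ and $\eta_0$,
\[
|h_k(\tau(z))|\leq e^{-\gamma k}\ \text{ on }S,\qquad |h_k(\delta)|\leq e^{-\gamma k}.
\]
On the set in \eqref{eq:tube} we have $\tau=t+O(1/k)$, so $h_k(\tau)$ is bounded there. The maximum of $|h_k|$ on a segment is attained at an endpoint. Hence \eqref{eq:fbound} gives $|u(z)|\leq C\max(|h_k(\tau(z))|,|h_k(\delta)|)$ for complex $z$. Cauchy's inequality on polydiscs of radius $1/k$ proves both estimates.
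\end{proof}

We will obtain $f$ from a Volterra equation
\begin{equation}\label{eq:volterra}
g(t)+\int_\delta^tJ(t,t')g(t')\,dt'=h_k(t)g_0(t),
\end{equation}
where the matrix $J$ and the vector $g_0$ are bounded, holomorphic on $\D\times\D$ and $\D$, and independent of $k$. The Neumann series gives a holomorphic solution on $\D$. Gr\"onwall's inequality on the segment $[\delta,t]$ shows that it satisfies \eqref{eq:fbound}.

\section{Reduction to a local problem}\label{sec:reduction}

\subsection{Category argument}
Let $\mathcal L$ be the space of operators \eqref{eq:L} with continuous coefficients, with the topology of locally uniform convergence. Since the coefficients are real, it suffices to test (FUC) on real solutions.

A \emph{triple} $(Q,O,W)$ consists of open balls $W\subset Q\Subset\R\times X$ and an open set $O$. We say that $L$ \emph{satisfies} the triple if every solution $v\in C^{1,1}(\overline Q)$ which vanishes on $O\cap Q$ vanishes on $W$. This remains true if $Q$ and $O$ are enlarged and $W$ is shrunk. A triple is \emph{rational} if $Q$ and $W$ have rational centers and radii and $O$ is a finite union of such balls. After translating a given point to the origin, we call
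\[
(B_\delta,\ \{\varphi<-\eta\},\ B_\eta),\qquad\varphi(z)=\nu\cdot z+A|z|^2,
\]
a \emph{standard triple}.

Fix a basis of $\R^m$. An operator fails to satisfy a triple if and only if it belongs to one of the countably many sets
\begin{equation}\label{eq:N}
\begin{split}
\mathcal N=\{L:\ &Lv=0,\ v|_{O\cap Q}=0\text{ and }\omega\cdot v(z_1)\geq1/l\\
&\text{for some $v$ with }\|v\|_{C^{1,1}(\overline Q)}\leq1\}.
\end{split}
\end{equation}
Here $\omega$ is a basis vector, $z_1\in W$ is rational and $l\in\mathbb N$. Each $\mathcal N$ is closed in $\mathcal L$. Indeed, a bounded sequence in $C^{1,1}$ has a subsequence converging in $C^1$, with second derivatives converging weak-$*$ in $L^\infty$. Thus the operators satisfying a given triple form a $G_\delta$ set.

\begin{lemma}\label{lem:Gdelta}
The operators with (FUC) form a $G_\delta$ subset of $\mathcal L$. If $L$ is smooth and has (FUC), then the same uniqueness holds for distribution solutions.
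\end{lemma}
\begin{proof}
Say that a triple is \emph{swept} for $L$ if there is a smooth $\psi$ such that $d\psi$ is subsonic on $\overline Q$, $\psi<0$ on $\overline W$, and $\psi>0$ on $\partial Q\setminus O$. This is an open condition on $L$. An operator with (FUC) satisfies every swept triple. Otherwise $\psi$ would have a negative minimum on the support of a solution, attained at a point of $Q$, and (FUC) would fail there.

Conversely, let $v$ vanish on one side of a $C^2$ surface through $0$ with subsonic conormal $\nu$. For $A$ large and $\delta_0$ small, $v=0$ on $\{\varphi<0\}\cap B_{\delta_0}$. For small $\delta$ and $\eta\ll\delta^2$, the standard triple is swept by
\begin{equation}\label{eq:psi}
\psi=\varphi+|z|^2-\delta^2/2.
\end{equation}
Enlarging $Q$ and $O$ slightly and shrinking $W$, we obtain a swept rational triple with
\begin{equation}\label{eq:rational}
\overline Q\subset B_{\delta_0},\qquad\overline O\subset\{\varphi<0\},\qquad0\in W.
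\end{equation}
So $L$ has (FUC) if and only if, for each rational triple, either the triple is not swept or $L$ satisfies it. This is a $G_\delta$ condition.

If $L$ is smooth and $v$ is a distribution, convolve $v$ in $t$ with a mollifier. The result is a smooth solution, since the spatial part of $L$ is elliptic. By \eqref{eq:rational} it vanishes on $O\cap Q$ if the mollifier is narrow, and hence on $W$. Passing to the limit gives $v=0$ on $W$.
\end{proof}

\begin{lemma}\label{lem:baire}
Let $L_P$ be a family of operators with a fixed analytic principal part, parametrized by $P\in C^1(X;\R^d)$. Suppose that $P\mapsto L_P\in\mathcal L$ is continuous and that $L_P$ has analytic coefficients for polynomial $P$. Assume the following.
\begin{itemize}
\item[$(*)$] For every $N\geq1$, every base point, every subsonic $\nu$ with $\nu_0>0$ and every $A>0$, there are standard triples with arbitrarily small $\delta$, each satisfied by $L_P$ for a residual set of $P\in C^N(X)$.
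\end{itemize}
Then $L_P$ has (FUC) for a residual set of $P\in C^\infty(X)$.
\end{lemma}
\begin{proof}
By time reversal, $(*)$ also holds for $\nu_0<0$. If $\nu_0=0$, the level sets of \eqref{eq:psi} are noncharacteristic in $\overline{B_\delta}$ for small $\delta$. By Holmgren's theorem and the minimum argument above, the standard triple is then satisfied for every polynomial $P$. Polynomials are dense in $C^N(X)$, so it is satisfied on a dense $G_\delta$ set. Thus $(*)$ holds for all subsonic $\nu$.

Fix $N$, and consider all rational triples that are satisfied on a residual subset of $C^N(X)$. Let $\mathcal R_N$ be the intersection of these countably many subsets. Every standard triple in $(*)$ with $\delta<\delta_0$ can be weakened to a rational triple obeying \eqref{eq:rational}. So $L_P$ has (FUC) for all $P\in\mathcal R_N$.

Write the set in Lemma \ref{lem:Gdelta} as $\bigcap_i\mathcal U_i$ with $\mathcal U_i$ open. For every $N$, the set $\{P:L_P\in\mathcal U_i\}$ is open and dense in $C^N(X)$. Its smooth elements are therefore dense in every $C^N(X)$, so they form an open dense subset of $C^\infty(X)$.
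\end{proof}

Note that $\delta$ and $\eta$ in $(*)$ may depend on $N$.

\subsection{Laplace transforms}

\begin{lemma}\label{lem:laplace}
Let $\re\kappa>0$. There is $c_\kappa>0$ with the following property. Let $g_j$ be continuous functions on $[0,\infty)$, supported in a fixed bounded interval, which converge uniformly to $g$ along a sequence $j\to\infty$. If $\mu>0$ and, for large $j$,
\[
\Bigl|\int_0^\infty g_j(t)e^{-k\kappa t}\,dt\Bigr|\leq e^{-\mu j}\qquad\text{for all }k\in[j,2j],
\]
then $g=0$ on $[0,c_\kappa\mu]$.
\end{lemma}
\begin{proof}
The Laplace transforms $G_j$ are uniformly bounded in $\re\sigma\geq0$. Let $\varpi$ be the harmonic measure of the segment $[\kappa,2\kappa]$ in the right half plane slit along this segment. By Hopf's lemma, $\varpi(\sigma)\geq c_\kappa\sigma$ for small $\sigma>0$. For fixed $\sigma>0$ and large $j$, the two constants theorem gives
\[
|G_j(\sigma)|\leq Ce^{-\mu j\varpi(\sigma/j)}\leq Ce^{-b\sigma},\qquad b=c_\kappa\mu.
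\]
The Laplace transform of $g$ obeys the same bound for all $\sigma>0$. Hence the entire function $\int_0^bg(t)e^{\sigma(b-t)}dt$, which has exponential type, is bounded on both coordinate axes. It is constant by the Phragm\'en--Lindel\"of principle, and it tends to $0$ as $\sigma\to-\infty$. Thus $g=0$ on $[0,b]$.
\end{proof}

\section{Toy model: multi-velocity wave system}\label{sec:toy}

We first couple the sheets by a potential, in which case one scalar Volterra equation is enough. The theorem covers the $k$-velocity wave systems of \cite{Yi26} with analytic speeds and first order terms. We write $\Sym_m$ for the real symmetric $m\times m$ matrices.

\begin{theorem}\label{thm:toy}
Let $a^{jk}$ and $b^j$ be analytic on $X$ and assume \textbf{(F)}. Then $L$ has (FUC) for a residual set of $V\in C^\infty(X;\Sym_m)$.
\end{theorem}
\begin{proof}
We verify $(*)$. Fix $N$, $\nu$ and $A$, with the base point at the origin. Choose a basis of $\R^m$ whose vectors $\omega$ satisfy $\omega\cdot e(0,\nabla_x\Phi_0(0))\neq0$. Apply Lemma \ref{lem:test} with $\theta=0$ to the transposed operators $L_V^t$ with $V$ polynomial. They have the same principal symbol as $L_V$, and their coefficients are holomorphic on a common polydisc. We take $\D$ and $\eta_0$ so small that $\omega\cdot w_0\neq0$ on $\overline\D\times\{y\}$, and $\delta$ so small that $\partial_t\varphi\geq\nu_0/2$ on $B_\delta$. Set
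\[
\mu=\frac{\gamma}{4(N+n+1)}.
\]
Choose $\eta\leq\eta_0$ so small that for every $(t_1,y)\in B_\eta$,
\begin{equation}\label{eq:eta}
t_1<t_y+c_\kappa\mu,\qquad(t_1,y),\ (t_y,y)\in B_{\delta/2}.
\end{equation}
This fixes a standard triple, independently of $V$. We must show that each set \eqref{eq:N} has empty interior as a set of $V\in C^N$. Suppose that one of them, with $z_1=(t_1,y)$, contains an open set. Choose a polynomial $V$ in this open set.

\emph{Step 1: the scatterer.} Let $\beta\geq0$ be smooth and supported in the unit ball of $\R^n$, with integral one. Put $\beta_r(x)=r^{-n}\beta((x-y)/r)$. For large $j$ let
\begin{equation}\label{eq:sr}
s=e^{-\gamma j/2},\qquad r=s^{1/(N+n+1)}=e^{-2\mu j}.
\end{equation}
Then $\|s\beta_r\|_{C^N}\leq Cr$, so $V_j=V+s\beta_r\,\omega\otimes\omega$ lies in the open set. Let $v_j$ be a solution for $V_j$ as in \eqref{eq:N}. Along a subsequence $v_j\to v$ in $C^1$. The limit vanishes where $\varphi\leq-\eta$, and $\omega\cdot v(z_1)\geq1/l$.

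\emph{Step 2: the test.} For $k\in[j,2j]$ we choose $f$ in \eqref{eq:u} so that $\omega\cdot u(t,y)=h_k(t)$. After division by $\omega\cdot w_0(t,y)$ this is an equation of the form \eqref{eq:volterra}. So $u$ solves $L_V^tu=0$ and satisfies \eqref{eq:shell} and \eqref{eq:tube}. From now on, $C$ may depend on $V$ and $y$, but not on $j$ or $k$.

Let $\chi\in C_c^\infty(B_\delta)$ equal $1$ on $B_{\delta/2}$. The identity $\int u\cdot L_V(\chi v_j)\,dz=0$ reads
\[
s\int\beta_r\chi\,(\omega\cdot v_j)(\omega\cdot u)\,dz=\int u\cdot[L_V,\chi]v_j\,dz.
\]
The integrand on the right is supported in $S$, so the right side is $O(k^2e^{-\gamma k})$.

In the tube $|x-y|\leq r$, the function $v_j$ vanishes for $t\leq t_y-Cr$, and $Cr\leq1/k$ for large $j$. By \eqref{eq:tube}, the function $\chi(\omega\cdot v_j)(\omega\cdot u)$ is Lipschitz in this tube with constant $Ck^2$. Replacing it by its value at $x=y$, we obtain for large $j$
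\begin{equation}\label{eq:born}
\Bigl|\int_{t_y}^\infty(\chi\,\omega\cdot v_j)(t,y)h_k(t)\,dt\Bigr|\leq Ck^2\bigl(s^{-1}e^{-\gamma k}+r\bigr)\leq e^{-\mu j}.
\end{equation}

\emph{Step 3: conclusion.} By Lemma \ref{lem:laplace}, $(\chi\,\omega\cdot v)(t,y)=0$ for $t\leq t_y+c_\kappa\mu$. By \eqref{eq:eta} this gives $\omega\cdot v(z_1)=0$, a contradiction.
\end{proof}

\section{Application to Lam\'e system and anisotropic elasticity}\label{sec:lame}

We write the stiffness tensor as $\rho\sC$, where $\rho=e^q$ is the density and $\sC(x)$ is a symmetric positive definite map on $\Sym_n$. With $\varepsilon(u)$ the symmetric gradient, the elastic wave operator is
\[
L_{\sC,q}u=\partial_t^2u-\rho^{-1}\operatorname{div}\bigl(\rho\,\sC\varepsilon(u)\bigr).
\]
It has the form \eqref{eq:L}. The principal part, and hence every wave speed, depends only on $\sC$. The density enters only through first order terms that are linear in $\nabla q$.

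We call $\sC$ \emph{admissible} if \textbf{(F)} holds and, at every $x$, the symmetrized products $\xi\odot e(x,\xi)$, $\xi\neq0$, span $\Sym_n$. Both conditions on $\sC(x)$ are open. The Lam\'e system corresponds to
\[
\sC E=(c_P^2-2c_S^2)(\operatorname{tr}E)I+2c_S^2E.
\]
It is always admissible, with $c=c_P|\xi|$ and $e=\xi/|\xi|$.

\begin{theorem}\label{thm:elastic}
Let $X\subset\R^n$ be open, $n\geq2$.
\begin{enumerate}
\item For every analytic admissible $\sC$, the operator $L_{\sC,q}$ has (FUC) for a residual set of $q\in C^\infty(X)$.
\item (FUC) holds on a residual subset of the smooth isotropic media $(\sC,q)$, and on a residual subset of the smooth admissible media.
\end{enumerate}
\end{theorem}

\subsection{Prescribing strain and velocity}
A density scatterer couples to the strain as well as to the velocity of the test wave. We isolate the velocity by superposing several fast waves.

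\begin{lemma}\label{lem:jets}
Let $\sC$ be analytic and admissible. After decreasing $\eta_0$ in Lemma \ref{lem:test}, the following holds for every polynomial $q$, every $\omega\in\R^n$ and all large $k$. There is a solution of $L_{\sC,q}u=0$ near $\overline{B_\delta}$ which satisfies \eqref{eq:shell}, \eqref{eq:tube} and
\[
\varepsilon(u)(t,y)=0,\qquad\partial_tu(t,y)=h_k(t)\omega.
\]
\end{lemma}
\begin{proof}
Let $\mathcal E=(\Sym_n\otimes\C)\oplus\C^n$. We claim that the vectors $(\zeta'\odot e,\zeta_0e)$ span $\mathcal E$ when $\zeta$ runs over any nonempty open subset of $\{p(0,\cdot)=0\}$ near $\zeta^*$. Suppose that $(E,w)$ annihilates them. In \eqref{eq:zeta} we may assume that $\xi+s\nu'$ lies in a complex ball about $\xi$ on which $c$ and $e$ are holomorphic. By homogeneity and analytic continuation,
\[
E:(\xi\odot e(\xi))+c(\xi)\,w\cdot e(\xi)=0
\]
on an open set of real $\xi$, and then on all of $\R^n\setminus0$. The identity does not depend on the sign of $e$. Since $a(-\xi)=a(\xi)$, replacing $\xi$ by $-\xi$ shows that both terms vanish. So $E$ and $w\otimes w$ annihilate every $\xi\odot e(\xi)$. Admissibility gives $E=0$ and $w=0$, which proves the claim.

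By the claim, Lemma \ref{lem:phase}(1) and compactness of $\overline\D$, there are finitely many $\theta_i\in\Theta$ such that the vectors belonging to $\zeta=d\Phi_{\theta_i}(t,0)$ span $\mathcal E$ for every $t\in\overline\D$. After decreasing $\eta_0$, the same holds at $(t,y)$ for $|y|\leq\eta_0$. These choices do not involve $q$.

Let $u$ be the sum of the solutions \eqref{eq:u} with parameters $\theta_i$ and functions $f_i$, where $f_i(\delta)=0$. Write $f=(f_i)$ and $f(t)=\int_\delta^tf'$. Differentiating \eqref{eq:u} gives
\[
(\varepsilon(u),\partial_tu)(t,y)=Y(t)f'(t)+\int_\delta^tY_1(t,t')f'(t')\,dt'.
\]
The matrices $Y$ and $Y_1$ are holomorphic near $\overline\D$ and $\overline\D\times\overline\D$. The columns of $Y$ are nonzero multiples of the spanning vectors, so its maximal minors have no common zero on $\overline\D$. By B\'ezout's identity for holomorphic functions and Cramer's rule, $Y$ has a right inverse $Y^+$ holomorphic near $\overline\D$. With $f'=Y^+g$, the required conditions become \eqref{eq:volterra} with $g_0=(0,\omega)$. Hence $g$, $f'$ and $f$ satisfy \eqref{eq:fbound}, and Lemma \ref{lem:test} gives the estimates.
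\end{proof}

\subsection{Density scatterers}
\begin{proof}[Proof of Theorem \ref{thm:elastic}]
For (1) we verify $(*)$ with $P=q$. Choose $\delta$, $\mu$, $\eta$ and $\chi$ as in the proof of Theorem \ref{thm:toy}, with $\eta_0$ from Lemma \ref{lem:jets}. Suppose that a set \eqref{eq:N} contains a $C^N$ neighborhood of a polynomial $q$. With $s$ and $r$ as in \eqref{eq:sr}, it contains $q+\log(1+s\beta_r)$ for large $j$. Let $v_j$ be corresponding solutions, and $v$ their $C^1$ limit along a subsequence.

Put $\mathcal B(v,u)=\sC\varepsilon(v):\varepsilon(u)-\partial_tv\cdot\partial_tu$, and take $u$ from Lemma \ref{lem:jets} with $k\in[j,2j]$. The weak forms of the two equations give
\[
\int\rho\,(1+s\beta_r)\,\mathcal B(v_j,\chi u)\,dz=0,\qquad\int\rho\,\mathcal B(\chi v_j,u)\,dz=0.
\]
Subtract them. All terms containing a derivative of $\chi$ are supported in $S$, so
\[
s\int\beta_r\,\rho\chi\,\mathcal B(v_j,u)\,dz=O(k^2e^{-\gamma k}).
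\]
As before, $\rho\chi\mathcal B(v_j,u)$ is Lipschitz with constant $Ck^2$ in the tube $|x-y|\leq r$, because $\|v_j\|_{C^{1,1}}\leq1$. On $x=y$ we have $\mathcal B(v_j,u)=-h_k\,\omega\cdot\partial_tv_j$. So \eqref{eq:born} holds with $\partial_tv_j$ in place of $v_j$. By Lemma \ref{lem:laplace}, $(\chi\,\omega\cdot\partial_tv)(t,y)=0$ for $t\leq t_y+c_\kappa\mu$. Since $v(t,y)=0$ for $t\leq t_y$, \eqref{eq:eta} gives $\omega\cdot v(z_1)=0$. This contradiction proves (1).

For (2), both spaces of media are $G_\delta$ subsets of Fr\'echet spaces, so they are Baire spaces. In both, (FUC) is a $G_\delta$ property by Lemma \ref{lem:Gdelta}. By Whitney's approximation theorem in the fine topology, the media with analytic $\sC$ are dense in both. So (1) shows that the media with (FUC) are dense.
\end{proof}

\subsection{Failure for analytic media}
For constant coefficients, null solutions exist across every characteristic hyperplane \cite[Theorem 8.6.7]{Hor90}. The classical progressing wave construction gives the corresponding local fact here.

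\begin{proposition}\label{prop:analytic}
A Lam\'e system whose coefficients are analytic near some point does not have (FUC).
\end{proposition}
\begin{proof}
Take the point as the origin. Let $\Phi=t-\phi(x)$, where $\phi$ is real analytic, $\phi(0)=0$ and $c_S|\nabla\phi|=1$. Apply Lemma \ref{lem:amplitude} to $p=\zeta_0^2-c_S^2\,\zeta'\cdot\zeta'$. The series
\[
v=\sum_{j\geq0}w_j\,\frac{\max(\Phi,0)^{j+3}}{(j+3)!}
\]
converges in $C^2$ near $0$ and solves the system. It vanishes for $\Phi<0$ and equals $w_0\Phi^3/6+O(\Phi^4)$ for $\Phi>0$. The covector $d\Phi$ is subsonic because $c_S<c_P$.
\end{proof}

\begin{remark}
Both (FUC) and its failure are thus dense among smooth Lam\'e systems. In particular, no open condition on finitely many derivatives of the coefficients, such as the leakage condition $\nabla\rho\neq0$ of \cite{Yi26}, can imply (FUC).
\end{remark}

\section{Controllability in the fast region}\label{sec:control}

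Under \textbf{(F)}, the norm $F(x,w)=\sup\{\xi\cdot w:c(x,\xi)\leq1\}$ is a smooth, reversible, strongly convex Finsler metric. For the Lam\'e system it is $|w|/c_P(x)$. For an open set $Y\subset X$, let $d_Y$ be the distance defined by $F$-lengths of paths in $Y$.

\begin{lemma}\label{lem:global}
Let $L$ be smooth, with \textbf{(F)} and (FUC), and let $B\subset Y$ be open. A distribution solution on $(-T,T)\times Y$ which vanishes on $(-T,T)\times B$ vanishes where $|t|+d_Y(x,B)<T$.
\end{lemma}
\begin{proof}
Fix $\epsilon>0$. Near any point there is a constant smooth norm $F_0$ with $F\leq F_0\leq(1+\epsilon)F$. Suppose that $v$ vanishes near $[t_0-\sigma,t_0+\sigma]\times\{y\}$, with $\sigma$ small. For $\epsilon'>0$ put
\[
\psi=F_0(x-y)+\bigl((t-t_0)^2+\epsilon'\bigr)^{1/2}.
\]
For $x\neq y$ we have $|\partial_t\psi|<1\leq c(x,\nabla_x\psi)$. If $\supp v$ met $\{\psi<\sigma\}$, then $\psi$ would attain its minimum on $\supp v$ at a point with $x\neq y$, contrary to (FUC). Letting $\epsilon'\to0$, we get $v=0$ where $|t-t_0|+F_0(x-y)<\sigma$.

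By varying $t_0$, we see that a time interval of vanishing near $y$ passes to a nearby point $x$ with a loss of at most $F_0(x-y)$ at each end. Repeat this along a finely divided polygonal path from $B$ to $x$, and let $\epsilon\to0$.
\end{proof}

Let $\Omega\Subset X$ be a connected domain with smooth boundary and outer normal $\mathbf n$, and write $d=d_\Omega$. For $E\subset\overline\Omega$ put
\[
\Omega(E,T)=\{x\in\Omega:d(x,E)<T\}.
\]
Let $\Gamma\subset\partial\Omega$ be open and nonempty. For $f\in C_c^\infty((0,\infty)\times\Gamma;\R^n)$, let $u^f$ solve $L_{\sC,q}u=0$ in $\Omega$ with zero initial data and traction $\rho\,\sC\varepsilon(u)\mathbf n=f$ on $\partial\Omega$. Let $\mathcal A\geq0$ be the spatial part of $L_{\sC,q}$ with zero traction, which is self-adjoint in $L^2(\Omega,\rho\,dx)$. The $L^2$ spaces of subsets are regarded as subspaces of this space.

\begin{theorem}\label{thm:control}
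Let $(\sC,q)$ be a smooth admissible medium with (FUC). For all $\Omega$, $\Gamma$ and $T>0$, the states $u^f(T)$ form a dense subspace of $L^2(\Omega(\Gamma,T))$. The same holds for displacement controls $u|_{\partial\Omega}=f$.
\end{theorem}
\begin{proof}
The energy flux satisfies
\[
|\sC\varepsilon(u):(\partial_tu\odot\xi)|\leq c(x,\xi)\,|\partial_tu|\,\bigl(\sC\varepsilon(u):\varepsilon(u)\bigr)^{1/2}.
\]
So the usual energy estimate gives propagation with speed one for $d$, and $u^f(T)\in L^2(\Omega(\Gamma,T))$.

Let $g$ in this space be orthogonal to all $u^f(T)$, and put $v=\mathcal A^{-1/2}\sin(t\sqrt{\mathcal A})g$. By Green's formula,
\[
0=\langle u^f(T),g\rangle=\int_0^T\!\!\int_\Gamma f(t)\cdot v(T-t)\,dS\,dt.
\]
Since $v$ is odd in $t$, its trace vanishes on $(-T,T)\times\Gamma$, and so does its traction. Its extension by zero across $\Gamma$ is therefore a solution on $(-T,T)\times Y$, where $Y$ is the union of $\Omega$ and a thin neighborhood of $\Gamma$. Apply Lemma \ref{lem:global} with $B=Y\setminus\overline\Omega$. It shows that $v=0$ near $\{0\}\times\Omega(\Gamma,T)$, so $g=\partial_tv(0)=0$.

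For displacement controls, use the Dirichlet realization of $\mathcal A$. Green's formula then gives the vanishing of the traction of $v$ on $\Gamma$, and the rest is unchanged.
\end{proof}

There is also an interior version. If $B\subset\Omega$ is open and $\sigma>0$, then
\begin{equation}\label{eq:interior}
\overline{\operatorname{span}}\{\cos(t\sqrt{\mathcal A})\phi:\ \phi\in L^2(B),\ 0\leq t<\sigma\}=L^2(\Omega(B,\sigma)).
\end{equation}
One inclusion is finite speed. For the other, if $g$ is orthogonal to the left side, then $\cos(t\sqrt{\mathcal A})g$ vanishes on $(-\sigma,\sigma)\times B$ and Lemma \ref{lem:global} applies.

\section{An inverse problem in optimal time}\label{sec:inverse}

Define the local traction-to-displacement map by $\Lambda^{2T}_\Gamma f=u^f|_{(0,2T)\times\Gamma}$. By finite speed of propagation it carries no information about the medium beyond the closure of $\Omega(\Gamma,T)$. Subscripts $1,2$ below refer to two media.

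\begin{theorem}\label{thm:inverse}
Let $(\sC_1,q_1)$ and $(\sC_2,q_2)$ be smooth admissible media with (FUC). Let $\Gamma\subset\partial\Omega$ be any nonempty open set and $T>0$. If their maps $\Lambda_\Gamma^{2T}$ agree, then $\Omega_1(\Gamma,T)=\Omega_2(\Gamma,T)$, and $\rho_1=\rho_2$ and $\sC_1=\sC_2$ on this set.
\end{theorem}

For the Lam\'e system, twice the pressure filling time from $\Gamma$ is thus the threshold for recovering the density and both Lam\'e parameters. The proof follows the Boundary Control method \cite{BK92,KKL01}. Rigid motions take the role that harmonic functions play in Belishev's treatment of the acoustic equation \cite{Bel07}.

\begin{proof}
Write $\Omega_i^T=\Omega_i(\Gamma,T)$.

\emph{Step 1: a unitary map.} The function $I(t,t')=\langle u^f(t),u^h(t')\rangle$ has zero Cauchy data on the axes and satisfies Blagoveshchenskii's identity
\[
(\partial_t^2-\partial_{t'}^2)I=\int_\Gamma\bigl(f(t)\cdot u^h(t')-u^f(t)\cdot h(t')\bigr)\,dS.
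\]
So $I(T,T)$ is the same for both media. By Theorem \ref{thm:control}, the rule $u_1^f(T)\mapsto u_2^f(T)$ extends to a unitary map
\[
U:L^2(\Omega_1^T,\rho_1dx)\to L^2(\Omega_2^T,\rho_2dx).
\]
It has the following properties.
\begin{enumerate}
\item[(a)] $U$ maps $L^2(\Omega_1(\Gamma',\sigma))$ onto $L^2(\Omega_2(\Gamma',\sigma))$ for open $\Gamma'\subset\Gamma$ and $\sigma\leq T$.
\item[(b)] $U\cos(t\sqrt{\mathcal A_1})\phi=\cos(t\sqrt{\mathcal A_2})U\phi$ for $0\leq t<T$ and $\phi\in L^2(\Omega_1(\Gamma,T-t))$.
\item[(c)] $U(1_{\Omega_1^T}R)=1_{\Omega_2^T}R$ for every infinitesimal rigid motion $R$.
\end{enumerate}
For (a), use controls supported in $(T-\sigma,\infty)\times\Gamma'$. For (b), it suffices to take $\phi=u_1^f(T)$ with $f$ supported in $(t,T)\times\Gamma$. Extend $f$ oddly about time $T$. Duhamel's formula and the addition formula for the sine give $\cos(t\sqrt{\mathcal A_i})u_i^f(T)=u_i^h(T)$ with $h=\frac12(f(\cdot+t)+f(\cdot-t))$, for both $i$. For (c), note that $\varepsilon(R)=0$ gives $\partial_t^2\langle u_i^f,R\rangle=\int_\Gamma f\cdot R\,dS$. So $\langle u_i^f(T),R\rangle$ does not depend on $i$.

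\emph{Step 2: a criterion for $U$ to be the identity.} Let $\mathfrak M$ be the $\sigma$-algebra of Borel sets $E\subset\Omega_1^T$ such that $U1_EU^{-1}=1_{E'}$ for some Borel set $E'$. We claim that if $\mathfrak M$ contains all Borel subsets of an open set $G$, then $U$ is the identity on $L^2(G)$ and $\rho_1=\rho_2$ on $G$.

By (c), $U(1_ER)=1_{E'}R$ for $E\in\mathfrak M$. The span of the products $R\cdot\widetilde R$ of rigid motions contains $1$, the coordinates $x_i$, and $|x|^2$. Since $U$ is unitary,
\[
\int_E\rho_1|x-y|^2dx=\int_{E'}\rho_2|x-y|^2dx\qquad\text{for every }y\in\R^n.
\]
Partition $G$ into finitely many Borel sets $E_l$ of diameter at most $\epsilon$, and choose $y_l\in E_l$. The sets $E_l'$ partition $G'$ up to null sets, and $\sum_l\int_{E_l'}\rho_2|x-y_l|^2dx\leq C\epsilon^2$. For a Lipschitz vector field $\phi$ we have
\[
U\sum_l1_{E_l}\phi(y_l)=\sum_l1_{E_l'}\phi(y_l).
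\]
Letting $\epsilon\to0$ gives $U(1_G\phi)=1_{G'}\phi$. Comparing norms for all $\phi$ yields $\rho_11_G=\rho_21_{G'}$ almost everywhere, and the claim follows.

The hypothesis of the claim holds if $G\in\mathfrak M$ and countably many continuous $\mathfrak M$-measurable functions on $G$ separate its points. Indeed, every compact subset of $G$ is then the preimage of a compact set under the map formed by these functions.

\emph{Step 3: near $\Gamma$.} Shrinking $\Gamma'$ to a point in (a) shows that $\min(d_1(\cdot,y),T)$ is $\mathfrak M$-measurable for $y\in\Gamma$. Let $y_0\in\Gamma$ and $G=\Omega_1(\{y_0\},\sigma)$, with $\sigma$ small. Then $G\in\mathfrak M$, and the nearest boundary points to points of $G$ lie in $\Gamma$, within $2\sigma$ of $y_0$. Suppose that $x,x'\in G$ have the same distances to a dense set of such boundary points. Then they have a common nearest boundary point, at the same distance. Both lie on the inward normal geodesic from that point, so $x=x'$. By Step 2, $U$ is the identity on $L^2(G)$.

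\emph{Step 4: continuation.} Let $G_*$ be the largest open subset of $\Omega_1^T$ such that $U$ is the identity on $L^2(G_*)$. Let $x_0\in\Omega_1^T$ belong to its closure. Choose $\sigma>0$ such that $d_1(x_0,\Gamma)<T-2\sigma$ and the ball of radius $2\sigma$ about $x_0$ lies in a geodesically convex normal neighborhood inside $\Omega$. Take an open ball $B\subset G_*$ within distance $\sigma/4$ of $x_0$.

By (b) and \eqref{eq:interior}, $U$ maps $L^2(\Omega_1(B',\sigma'))$ onto $L^2(\Omega_2(B',\sigma'))$ for all balls $B'\subset B$ and all $\sigma'\leq\sigma$. So $\min(d_1(\cdot,y),\sigma)$ is $\mathfrak M$-measurable for $y\in B$. Fix $y_0\in B$. The set $G=\Omega_1(\{y_0\},\sigma/2)$ belongs to $\mathfrak M$ and contains $x_0$, and $d_1(\cdot,y)<\sigma$ on it for all $y\in B$.

Suppose that $x,x'\in G$ have the same distances to a dense set of $y\in B$. At a point $y\in B\setminus\{x,x'\}$, the functions $d_1(x,\cdot)$ and $d_1(x',\cdot)$ then have the same value and the same differential. So $x$ and $x'$ lie on the same geodesic from $y$ at the same distance, and $x=x'$. By Step 2, $x_0\in G_*$.

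Thus $G_*$ is open and closed in $\Omega_1^T$. Every point of $\Omega_1^T$ is joined to $\Gamma$ within $\Omega_1^T$, so Step 3 gives $G_*=\Omega_1^T$.

\emph{Step 5: the coefficients.} We now have $\rho_1=\rho_2$ on $\Omega_1^T$. Differentiating (b) twice at $t=0$ gives $\mathcal A_1\phi=\mathcal A_2\phi$ for $\phi\in C_c^\infty(\Omega_1^T)$. So the principal symbols agree there. The difference $\sC_1-\sC_2$, with components indexed by $ijkl$, is then antisymmetric in $j,l$ and symmetric in $i,j$, and hence it is zero. Exchanging the media shows that the coefficients also agree on $\Omega_2^T$. A path from $\Gamma$ of length less than $T$ for one medium therefore has the same length for the other. Hence $\Omega_1^T=\Omega_2^T$.
\end{proof}

\begin{remark}
The measurements were used only through the density weighted inner products $\langle u^f(T),u^h(T)\rangle$. For the analogous operator with displacement controls, Yi \cite{Yi26} shows that the singularities carry no collision data. Theorem \ref{thm:inverse} shows that, for traction controls and media with (FUC), the exact operator nevertheless determines the medium in the whole region that the waves reach.
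\end{remark}

\end{document}
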